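\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,geometry,titlesec,hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{.5em}{}[.]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\dt}{\operatorname{det}_2}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}

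\title{The instanton formula for the double-well $P(\phi)_2$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $P(\phi)_2$ quantum field on a circle of arbitrary length, without ultraviolet cutoff, for an even polynomial potential with two nondegenerate wells. We prove that in the semiclassical limit the gap between the two lowest eigenvalues of the Hamiltonian obeys the one-instanton formula. We obtain the exponent, the prefactor, which involves a renormalized determinant, and an expansion to all orders in $\hbar$. For the quartic potential the prefactor is explicit, and it contains the Dashen--Hasslacher--Neveu correction to the kink mass.
\end{abstract}

\tableofcontents

\section{Introduction and statement of the main theorem}

\subsection{Double-well field on a circle}
Let $\T=\R/\ell\Z$, where $\ell>0$ is arbitrary. Let $U\ge0$ be an even polynomial of degree $2p$ which vanishes only at $\pm1$, with $m^2\coloneqq U''(1)>0$. The classical energy $\int_\T\frac12|\partial_x\varphi|^2+U(\varphi)$ has the two minimizers $\varphi\equiv\pm1$. We are interested in the tunneling between them.

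Let $\omega=(m^2-\partial_x^2)^{1/2}$, let $\mu$ be the centered Gaussian measure on $\mathcal D'(\T)$ with covariance $(2\omega)^{-1}$, and let $H_0=\mathrm d\Gamma(\omega)$ be the free Hamiltonian on $L^2(\mu)$. We write $\phi_K$ for the projection of the field on the momenta $|\xi|\le K$, and $v_K$ for the variance of $\phi_K(x)$. We fix $z\in\R$ and define the Wick ordering of a polynomial $Q$ by
\[
\wick{Q(\phi)}=\lim_{K\to\infty}\bigl(e^{-\frac12(v_K+z)\partial^2}Q\bigr)(\phi_K)\,,
\]
the limit being taken after integration. The value $z=0$ is normal ordering in the vacuum of the circle. Normal ordering in the vacuum of the line is $z=z_\ell\coloneqq-\frac1\pi\sum_{n\ge1}K_0(nm\ell)$, where $K_0$ is the modified Bessel function. The Hamiltonian is
\begin{equation}\label{eq:H}
\boxed{H\coloneqq H_0+\frac1\hbar\int_\T\wick{V(\sqrt\hbar\,\phi(x))}\,dx\,,\qquad V(y)\coloneqq U(y)-\frac{m^2}2y^2\,.}
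\end{equation}
It is essentially self-adjoint on the intersection of the domains of its two terms and bounded from below, and $e^{-tH}$ is trace class and positivity preserving \cite{Si74,HK,GJ}. We denote its eigenvalues by $E_0\le E_1\le\cdots$. It commutes with the reflection $(\sigma\psi)(\phi)=\psi(-\phi)$, which exchanges the wells.

\subsection{Classical instanton}
Let $W$ be the smooth function on $\R$ such that $W^2=2U$ and $W>0$ on $(-1,1)$. The kink is the solution of $\dot k=W(k)$, $k(0)=0$. It is odd and tends exponentially to $\pm1$ as $t\to\pm\infty$. We set
\[
M\coloneqq\int_{-1}^1W=\int_\R\dot k^2\,,\qquad S\coloneqq\ell M\,,\qquad w(t)\coloneqq U''(k(t))-m^2\,.
\]
Seen as a function on the cylinder $\R\times\T$, the kink is an instanton of Euclidean action $S$. The Hessian of the action at $k$ is $-\Delta+m^2+w$, and it has the zero mode $\dot k$. Its renormalized determinant, with the zero mode removed, is
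\begin{equation}\label{eq:D}
\boxed{\fD\coloneqq\lim_{s\downarrow0}\frac1s\dt\bigl(1+w\,(m^2+s-\Delta)^{-1}\bigr)\,.}
\end{equation}
Here $\dt$ is the Carleman--Fredholm determinant on $L^2(\R\times\T)$. We check in Lemma \ref{lem:det} that $0<\fD<\infty$.

\subsection{Main result}
Our theorem gives the complete asymptotics of the gap.

\begin{theo}[Instanton formula]\label{th:main}
For $\hbar$ small enough, $E_0$ and $E_1$ are simple, with an even and an odd eigenfunction respectively. There are real numbers $c_1,c_2,\dots$, depending only on $U$, $\ell$ and $z$, such that for every $N\ge1$
\begin{equation}\label{eq:main}
\boxed{E_1-E_0=\Gamma_\hbar\Bigl(1+\sum_{j=1}^{N-1}c_j\hbar^j+O(\hbar^N)\Bigr)\,,\qquad
\Gamma_\hbar\coloneqq\sqrt{\frac{2S}{\pi\hbar\,\fD}}\,\exp\Bigl(-\frac S\hbar+\frac{z\ell}2\int_\R w\Bigr)\,.}
\end{equation}
\end{theo}

\begin{cor}[The $\phi^4_2$ model]\label{cor:quartic}
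Let $U(y)=\frac{m^2}8(y^2-1)^2$ and $\omega_j=(m^2+(2\pi j/\ell)^2)^{1/2}$. Then $M=2m/3$, $\int_\R w=-6m$ and
\begin{equation}\label{eq:Dquartic}
\fD=\frac{e^3}{12m^2}\prod_{j\in\Z\setminus\{0\}}\frac{(\omega_j-m)(2\omega_j-m)}{(\omega_j+m)(2\omega_j+m)}\,e^{3m/\omega_j}\,.
\end{equation}
For $z=0$ or $z=z_\ell$, and with $M_1\coloneqq m\bigl(\frac1{4\sqrt3}-\frac3{2\pi}\bigr)$, we have
\[
\lim_{\ell\to\infty}\,\lim_{\hbar\to0}\ \sqrt{\frac{\pi\hbar\ell}{2M}}\;e^{\ell(M/\hbar+M_1)}\,(E_1-E_0)=1\,.
\]
\end{cor}

Formulas such as \eqref{eq:main} are the basic prediction of instanton calculus \cite{Po,Co,ZJ}. For a scalar field in finite volume the formal computation goes back to M\"unster \cite{Mu}. In two space-time dimensions it was compared with numerical diagonalization by Rychkov and Vitale \cite{RV}. The number $M_1$ is the one-loop correction to the kink mass found by Dashen, Hasslacher and Neveu \cite{DHN}.

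For finitely many degrees of freedom, tunneling is well understood since the works of Harrell \cite{Ha}, Simon \cite{Si84} and Helffer and Sj\"ostrand \cite{HS}. Recently Shapiro \cite{Sh} has also justified the dilute instanton gas in $\R^n$. Much less is known for quantum fields, where typical configurations are distributions and have infinite classical energy. The closest work is that of Aida. He found the semiclassical limit of the lowest eigenvalue of $P(\phi)_2$ Hamiltonians in finite volume \cite{Ai09}. For double wells on the line with a spatial cutoff, he proved the upper bound $\limsup\hbar\log(E_1-E_0)\le-d$, where $d$ is an Agmon distance \cite{Ai12}. We know of no matching lower bound, and of no determination of the prefactor, for any $P(\phi)_2$ Hamiltonian. Theorem \ref{th:main} provides both on the circle.

Renormalized determinants also occur in the Eyring--Kramers law for the stochastic Allen--Cahn equation \cite{BDW,TW} and in the low temperature expansion of the $\Phi^4_2$ measure \cite{GST}. These results concern an explicit measure on a fixed torus. In our problem the ground state is unknown and the instanton lives on an infinite cylinder.

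The length $\ell$ is fixed in Theorem \ref{th:main}. We do not treat the cut-off model on the line, and we do not exchange the two limits in Corollary \ref{cor:quartic}.

\subsection{Strategy of proof}
Our proof has parallels with the scheme used by Cazalis \cite{Ca} for tunneling in the diatomic Hartree model. There, a stability inequality confines the low energy states, and the first two eigenvalues are separated from the others. The gap is then estimated by the ground state substitution formula
\begin{equation}\label{eq:gs}
\langle g\psi,(-\Delta+\mathsf V-\lambda)g\psi\rangle=\|\psi\nabla g\|^2\qquad\text{if }(-\Delta+\mathsf V)\psi=\lambda\psi\,,
\end{equation}
with $g$ odd (see also \cite{Si84}). The right side only involves the passage from one well to the other. Hence errors much larger than the gap are harmless inside the wells.

We work on path space. Our stability inequality is Proposition \ref{prop:stab}. With a Laplace upper bound (Proposition \ref{prop:upper}), it gives the expansions of
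\[
Z_+(T)\coloneqq\Tr e^{-TH}\quad\text{and}\quad Z_-(T)\coloneqq\Tr(\sigma e^{-TH})
\]
when $T$ is a power of $\log(1/\hbar)$ (Proposition \ref{prop:Z}). The separation from the rest of the spectrum follows (Lemma \ref{lem:second}).

Formally, $Z_-/Z_+\approx T(E_1-E_0)/2$ \cite{ZJ}. The difficulty is that, for such $T$, an excited level contributes far more than $e^{-S/\hbar}$ to $Z_-$. So we must show that even and odd excited levels cancel. For this we multiply eigenfunctions by the sign of the mean field, as in \eqref{eq:gs}, at all levels at once. We do so in a Birman--Schwinger operator, built so that only complete passages between the wells contribute (Proposition \ref{prop:pairs}).

We also use Bogomolny's completion of the square \cite{Bo}, Nelson's estimate \cite{Ne}, the Chernoff bound for convex sets and the Faddeev--Popov treatment of the zero mode \cite{Co,ZJ}.

\subsection{Notations and conventions}
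We write $\eps=\sqrt\hbar$ and $L=\log(1/\hbar)$. The constants $c,C>0$, including those in exponents, depend only on $U,\ell,z$ and on their subscripts. We call $T$ \emph{admissible} if $L^2\le T\le L^A$. Here $A$ is any fixed number, and $\hbar$ is small depending on $A$. For admissible $T$, we have $e^{-cT}=O(\hbar^\infty)$ and $\hbar^cT^C\to0$.

We consider functions on $\R\times\T$ with $f(t+T,x)=\pm f(t,x)$, and integrate them over $\Lambda=[-\frac T2,\frac T2)\times\T$. The corresponding Sobolev spaces are $H^1_\pm$. With these boundary conditions we set $G=(m^2-\Delta)^{-1}$, $\|f\|_s^2=\langle f,G^{-s}f\rangle$ and $\|f\|=\|f\|_0$. Finally,
\[
\cS(f)=\int_\Lambda\tfrac12|\nabla f|^2+U(f)\,,\qquad q(t)=\frac1\ell\int_\T f(t,x)\,dx\,,\qquad f^\tau(t,x)=f(t+\tau,x)\,.
\]

\subsection{Organization of the paper}
Section \ref{sec:classical} deals with the classical action and Section \ref{sec:laplace} with the functional integrals. Theorem \ref{th:main} is proved in Section \ref{sec:gap}. The appendices contain a uniform version of Nelson's estimate and the proof of Corollary \ref{cor:quartic}.

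\section{Properties of the classical action}\label{sec:classical}

In this section $T$ is large. Let $k_T$ be a smooth odd antiperiodic function of $t$ which equals $k$ on $[0,\frac T2-2]$ and $1$ on $[\frac T2-1,\frac T2]$, obtained with a fixed cutoff profile. Then
\begin{equation}\label{eq:kT}
|\cS(k_T)-S|+\bigl|\|\dot k_T\|^2-S\bigr|+\|\cS'(k_T)\|_1\le Ce^{-cT}\,,
\end{equation}
where $\cS'(f)=-\Delta f+U'(f)$. We put
\[
\cM_+=\{-1,1\}\,,\quad S_+=0\,,\qquad\cM_-=\{k_T^\tau:\tau\in\R/2T\Z\}\,,\quad S_-=S\,.
\]

\subsection{Stability of the vacua and of the kink}

\begin{prop}[Stability]\label{prop:stab}
For all $f\in H^1_\pm$, with the distance taken in $L^2(\Lambda)$,
\[
\cS(f)\ge S_\pm+c\min\{1,\dist(f,\cM_\pm)^2\}-Ce^{-cT}\,.
\]
\end{prop}

\begin{proof}
We first consider a function $y$ of $t$ only, and write $I(y)=\int_0^T\frac12\dot y^2+U(y)$. The oscillation of $\int_0^y\sqrt{2U}$ is at most $I(y)$, and $U(y)\le I(y)/T$ at some point. So if $I(y)$ is small, then $y$ stays uniformly close to one of $\pm1$, and $\int_0^T(y\mp1)^2\le CI(y)$. This settles the periodic case.

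Let now $y$ be antiperiodic, with $I(y)\le M+\eta_0$ and $\eta_0$ small. After a translation, $y(0)=y(T)=0$. Let $t_*$ minimize $U(y)$ on $[T/3,2T/3]$, so that
\begin{equation}\label{eq:tstar}
U(y(t_*))\le\frac3T\int_{T/3}^{2T/3}U(y)\le\frac CT\,.
\end{equation}
Replacing $y$ by its translate $-y$ if necessary, we may assume that $y(t_*)$ is close to $1$. Let $r=\dot y-W(y)$ on $[0,t_*]$ and $r=\dot y+W(y)$ on $[t_*,T]$, and let $\delta=\|r\|_{L^2(0,T)}$. Completing the square,
\begin{equation}\label{eq:bog}
I(y)=\frac{\delta^2}2+2\int_0^{y(t_*)}W\ge\frac{\delta^2}2+M-CU(y(t_*))\,.
\end{equation}
In particular $\delta$ is small. On $[0,t_*]$, the difference $v=y-k$ solves $\dot v=b(t)v+r$, $v(0)=0$, where $b$ is a difference quotient of $W$. As long as $|v|$ is small, we have $b\le C$, and $b\le-m/2$ after a fixed time because $W'(1)=-m$. Thus
\[
|v(t)|\le C\int_0^te^{-m(t-t')/2}|r(t')|\,dt'\le C\delta\,.
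\]
By continuity this holds on all of $[0,t_*]$, and it gives $\|v\|_{L^2(0,t_*)}\le C\delta$. The same argument applies backwards from $T$. Hence $y$ is bounded and $\int_0^T(y-k_T)^2\le C(\delta^2+e^{-cT})$. Now \eqref{eq:tstar} improves to $U(y(t_*))\le C(\delta^2+e^{-cT})/T$, and \eqref{eq:bog} gives
\[
\delta^2\le4(I(y)-M)+Ce^{-cT}\,.
\]
This proves the one-dimensional statement. In particular $I(y)\ge M-Ce^{-cT}$ for every antiperiodic $y$.

For general $f$, we write $\cS(f)=\int_\T I(f(\cdot,x))\,dx+\frac12\|\partial_xf\|^2$. By the above,
\[
\eta\coloneqq\cS(f)-S_\pm+Ce^{-cT}\ge\tfrac12\|\partial_xf\|^2\,.
\]
Choose $x_0$ with $I(f(\cdot,x_0))\le\cS(f)/\ell$. If $\eta$ is small, then $f(\cdot,x_0)$ is within $C\sqrt\eta$ of $\cM_\pm$. We conclude since $\|f-f(\cdot,x_0)\|\le\ell\|\partial_xf\|$.
\end{proof}

\subsection{Cost of a passage between the wells}

\begin{lemma}[Crossing bounds]\label{lem:cross}
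Let $f\in H^1_+$.
\begin{enumerate}
\item[(i)] If $q$ vanishes somewhere, then $\cS(f)\ge c$.
\item[(ii)] Assume that $\R/T\Z$ contains two disjoint intervals of length $2T_1$, with $q\ge-\frac12$ on the first one and $q\le\frac12$ on the second one. Then $\cS(f)\ge2S(1-e^{-cT_1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\cS(f)$ is small, then by Proposition \ref{prop:stab} the function $q$ is close to $1$ or to $-1$ in $H^1$, hence uniformly. This gives (i).

For (ii), let $g_\pm(y)=|\int_{\pm1}^y\sqrt{2U}|$ and
\[
\beta_\pm(t)=\int_\T g_\pm(f(t,x))\,dx\,,\qquad\mathcal E(t)=\int_\T\tfrac12|\nabla f|^2+U(f)\,dx\,.
\]
We have $|\dot\beta_\pm|\le\mathcal E$ almost everywhere, and $\beta_++\beta_-\ge S$. Moreover, $\beta_\pm\le C_0\mathcal E$ at almost every time where $\pm q\ge-\frac12$. Indeed, if $\mathcal E(t)$ is small, then $f(t,\cdot)$ is uniformly close to $\pm1$, where $g_\pm\le CU$. Otherwise we use $g_\pm\le C(1+U)$.

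Let $t_+<t_-$ be the centers of the two intervals, and let $t'=t_++T_1$, $t''=t_--T_1$. With $\theta(t)=1-e^{-(t-t_+)/C_0}$, we have on $[t_+,t']$
\[
(\theta\beta_+)^{\boldsymbol\cdot}=\theta\dot\beta_++(1-\theta)\beta_+/C_0\le\mathcal E\,.
\]
Hence $\int_{t_+}^{t'}\mathcal E\ge\theta_1\beta_+(t')$, where $\theta_1=1-e^{-T_1/C_0}$. In the same way $\int_{t''}^{t_-}\mathcal E\ge\theta_1\beta_-(t'')$. Also $\int_{t'}^{t''}\mathcal E\ge|\beta_-(t')-\beta_-(t'')|$. Summing, $\int_{t_+}^{t_-}\mathcal E\ge\theta_1S$. The other arc between $t_+$ and $t_-$ contributes as much.
\end{proof}

\subsection{The fluctuation determinant}
With antiperiodic boundary conditions, we define
\[
w_T=V''(k_T)\,,\qquad u=\dot k_T/\|\dot k_T\|\,,\qquad\cK_T=G^{1/2}\bigl(w_T+|u\rangle\langle u|\bigr)G^{1/2}\,.
\]

\begin{lemma}[Convergence of the determinant]\label{lem:det}
The limit \eqref{eq:D} exists and is positive, and
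\[
\dt(1+\cK_T)\,e^{\langle u,Gu\rangle}=\fD+O(e^{-cT})\,.
\]
Moreover, there is $r>1$ such that $1+r\cK_T>0$ and $\dt(1+r\cK_T)\ge c$ for all large $T$.
\end{lemma}

\begin{proof}
Let $G_\infty,u_\infty,\cK_\infty$ be the same objects on $\R\times\T$. The operator $\cK_\infty$ is Hilbert--Schmidt. Formula \eqref{eq:gs} with $\psi=\dot k>0$ shows that $-\Delta+m^2+w$ is nonnegative, with kernel spanned by $u_\infty$. Its essential spectrum is $[m^2,\infty)$. Therefore $1+\cK_\infty>0$, and $1+r\cK_\infty>0$ for some $r>1$. With $G_s=(m^2+s-\Delta)^{-1}$, the formula for rank one perturbations reads
\[
\dt\bigl(1+(w+|u_\infty\rangle\langle u_\infty|)G_s\bigr)\,e^{\langle u_\infty,G_su_\infty\rangle}=\Bigl(1+\frac1s\Bigr)\dt(1+wG_s)\,.
\]
Letting $s\to0$ gives $\fD=\dt(1+\cK_\infty)e^{\langle u_\infty,G_\infty u_\infty\rangle}>0$.

Let $\gamma(t)=e^{-m|t|/4}$, and extend functions and kernels by zero outside $\Lambda$. We can write $w_T+|u\rangle\langle u|=\gamma B_T\gamma$, where $B_T$ converges in norm at rate $e^{-cT}$. The kernel of $G$ is the alternating sum of the translates of $G_\infty$ by multiples of $T$. It follows that $\gamma G\gamma\to\gamma G_\infty\gamma$ in Hilbert--Schmidt norm at rate $e^{-cT}$. Now $\dt(1+r'\cK_T)=\dt(1+r'B_T\gamma G\gamma)$, and $\dt$ is locally Lipschitz \cite[Chapter 9]{Si05}. So these determinants converge at the same rate, uniformly in $r'\in[0,r]$. The limit does not vanish on $[0,r]$, which also gives $1+r\cK_T>0$.
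\end{proof}

\section{Laplace's method on long tori}\label{sec:laplace}

\subsection{Functional integrals}
Let $\phi$ now be the centered Gaussian field with covariance $G$, periodic or antiperiodic in time. We keep the Wick constant $v_K+z$. It exceeds the variance of the new field $\phi_K$ by $z_T+o(1)$ as $K\to\infty$, where $z_T=z+O(e^{-mT})$. We define measures $\nu_\pm$ on fields $\varphi=\eps\phi$ by
\[
\nu_\pm(F)=Z^0_\pm\,\E\bigl[F(\eps\phi)e^{-\mathcal V}\bigr]\,,\qquad\mathcal V=\frac1\hbar\int_\Lambda\wick{V(\eps\phi)}\,,\qquad Z^0_\pm=\prod_{j\in\Z}(1\mp e^{-T\omega_j})^{-1}\,,
\]
where the $\omega_j$ are the eigenvalues of $\omega$. Note that $Z^0_\pm=1+O(e^{-mT})$, and that $\nu_\pm$ is invariant under $\varphi\mapsto\varphi^\tau$.

The Feynman--Kac--Nelson formula \cite{HK,GJ} states that, for bounded functions $F_i$ of the field and $t_1\le\dots\le t_n\le t_1+T$,
\begin{equation}\label{eq:FK}
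\Tr\bigl(F_1e^{-(t_2-t_1)H}F_2\cdots F_ne^{-(T+t_1-t_n)H}\bigr)=\nu_+\Bigl(\prod_iF_i\bigl(\eps^{-1}\varphi(t_i,\cdot)\bigr)\Bigr)\,.
\end{equation}
In particular $Z_+(T)=\nu_+(1)$. Integrating the Feynman--Kac kernel of $e^{-TH}$ over the antidiagonal instead of the diagonal, and using Mehler's formula in each mode, gives $Z_-(T)=\nu_-(1)$.

For $f\in H^1_\pm$, the Cameron--Martin theorem and the binomial formula for Wick powers give
\begin{gather}\label{eq:shift}
\nu_\pm(F)=Z^0_\pm\,e^{-\cS(f)/\hbar}\,\E\Bigl[F(f+\eps\phi)\,e^{-\eps^{-1}\langle\cS'(f),\phi\rangle-R_f}\Bigr]\,,\\
R_f=\sum_{j=2}^{2p}\eps^{j-2}R_{f,j}\,,\qquad R_{f,j}=\frac1{j!}\int_\Lambda V^{(j)}(f)\,\wick{\phi^j}\,.\notag
\end{gather}
We will use two Gaussian tail bounds. If $Y$ is a polynomial of degree at most $2p$ in $\phi$, then
\begin{equation}\label{eq:tails}
\PP\bigl(|Y|>\rho\|Y\|_{L^2(\PP)}\bigr)\le Ce^{-c\rho^{1/p}}\,,\qquad\PP(\|\phi\|_{-1}\ge\rho)\le e^{CT-c\rho^2}\,.
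\end{equation}
The first one is \cite[Theorem 6.7]{Ja}. The second one follows from $\Tr G^2\le CT$ and $\|G\|\le m^{-2}$.

We choose $a_0,\kappa>0$ such that $V''(y)\ge a_0y^{2p-2}-2\kappa$. Let $\Pi$ be the spectral projection of $G^{-1}$ on $[0,16\kappa]$. Its rank is at most $CT$, and $\|\Pi\phi\|\le C\|\phi\|_{-1}$. The following lemma is proved in Appendix \ref{app:nelson}.

\begin{lemma}[Uniform Nelson estimate]\label{lem:nelson}
Let $\hbar\le1$, $T\ge1$, $f\in H^1_\pm$ and $B=T+\|f\|_1$. Then $\|R_{f,j}\|_{L^2(\PP)}\le CB^C$ and, for all $\rho\ge0$,
\[
\E\bigl[e^{-2R_f}\one_{\{\|\Pi\phi\|\le\rho\}}\bigr]\le e^{CB^C+C\rho^2}\,,\qquad\E\bigl[e^{-2\mathcal V}\bigr]\le e^{CT/\hbar+CT^C}\,.
\]
\end{lemma}

\subsection{\emph{A priori} upper bounds}
A large deviation principle would lose a factor $e^{o(1/\hbar)}$, which is too much for us. The next proposition loses only $e^{T^C}$.

\begin{prop}[Laplace upper bounds]\label{prop:upper}
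Let $T$ be admissible.
\begin{enumerate}
\item[(i)] Let $\cC$ be an event defined by at most $T^2$ conditions of the form $q(t_i)\ge0$ or $q(t_i)\le0$. If $\cS\ge S'$ on $\cC\cap H^1_+$, with $S'\le3S$, then $\nu_+(\cC)\le e^{-S'/\hbar+T^C}$.
\item[(ii)] Let $\rho=T^{C}$ with $C$ large enough, and $\cN_\pm=\{\varphi:\min_{f\in\cM_\pm}\|\varphi-f\|_{-1}\le\rho\eps\}$. Then $\nu_\pm(\cN_\pm^c)=e^{-S_\pm/\hbar}O(\hbar^\infty)$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (ii), we let $\cC$ be the whole space. The maps $f\mapsto q(t_i)$ are continuous on $H^1_+$. Let $\Pi'$ be the $H^1_\pm$-orthogonal projection on the span of the range of $\Pi$ and of the vectors representing these maps. Its rank is $d\le CT^2$. The random vector $\Pi'\varphi\in H^1_\pm$ is well defined, and it has the same $\Pi$-component and the same values $q(t_i)$ as $\varphi$. Since $\|\Pi'\phi\|_1^2$ is a $\chi^2$ variable with $d$ degrees of freedom, Lemma \ref{lem:nelson} and the Cauchy--Schwarz inequality give
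\begin{equation}\label{eq:far}
\nu_\pm(\|\Pi'\varphi\|_1>T)\le\exp\Bigl(\frac{CT}\hbar+T^C-\frac{T^2}{8\hbar}\Bigr)\le e^{-3S/\hbar}\,.
\end{equation}
If $\|\Pi'\varphi\|_1\le T$, then $\|\Pi\varphi\|\le T/m$. We cover this ball of the range of $\Pi$ by closed cubes $Q$ of diameter $\eps$. As $L\le\sqrt T$, at most $e^{T^2}$ cubes are needed. Let $\cC_Q=\cC\cap\{\Pi\varphi\in Q\}$. By \eqref{eq:far}, it suffices to consider the cubes for which $\cC_Q$ contains an element of $H^1_\pm$ of norm at most $T$.

For such a cube, let $f_Q$ minimize $\cS$ on the closed convex set $\cC_Q\cap H^1_\pm$. By the Sobolev inequality $\cS(f_Q)\le T^C$, so $\|f_Q\|_1\le T^C$. The derivative $\cS'(f_Q)$ vanishes on the kernel of $\Pi'$. Thus, by minimality, we have for $\varphi\in\cC_Q$
\[
\langle\cS'(f_Q),\varphi-f_Q\rangle=\langle\cS'(f_Q),\Pi'\varphi-f_Q\rangle\ge0\,.
\]
We apply \eqref{eq:shift} with $f=f_Q$. On the event $f_Q+\eps\phi\in\cC_Q$, the linear term can be dropped and $\|\Pi\phi\|\le1$. Lemma \ref{lem:nelson} and \eqref{eq:tails} then give, for every $\rho'\ge0$,
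\begin{equation}\label{eq:cube}
\nu_\pm\bigl(\cC_Q\cap\{\|\varphi-f_Q\|_{-1}\ge\rho'\eps\}\bigr)\le\exp\Bigl(-\frac{\cS(f_Q)}\hbar+T^C-c\rho'^2\Bigr)\,.
\end{equation}
Taking $\rho'=0$ and summing over $Q$ proves (i).

For (ii), we distinguish two kinds of cubes. If $f_Q$ is at $\|\cdot\|_{-1}$-distance more than $\rho\eps/2$ from $\cM_\pm$, then $\cS(f_Q)\ge S_\pm+c\rho^2\hbar-\hbar$ by Proposition \ref{prop:stab}, and we use \eqref{eq:cube} with $\rho'=0$. Otherwise $\|\varphi-f_Q\|_{-1}\ge\rho\eps/2$ on $\cN_\pm^c$, and we use \eqref{eq:cube} with $\rho'=\rho/2$ and $\cS(f_Q)\ge S_\pm-\hbar$. Altogether,
\[
\nu_\pm(\cN_\pm^c)\le e^{-S_\pm/\hbar+T^C-c\rho^2}+e^{-3S/\hbar}\,.
\]
The constants here do not depend on $\rho$, so (ii) holds when $\rho$ is a large enough power of $T$.
\end{proof}

\subsection{Expansion of the partition functions}

\begin{prop}[Periodic and antiperiodic traces]\label{prop:Z}
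There are real numbers $b^\pm_j(T)$, independent of $\hbar$, with $|b_j^\pm(T)|\le T^{C_j}$, such that for all $N\ge1$ and all admissible $T$
\begin{align*}
Z_+(T)&=2\Bigl(1+\sum_{j=1}^{N-1}b_j^+(T)\hbar^j+O(\hbar^NT^{C_N})\Bigr)\,,\\
Z_-(T)&=T\,\Gamma_\hbar\Bigl(1+\sum_{j=1}^{N-1}b_j^-(T)\hbar^j+O(\hbar^NT^{C_N})\Bigr)\,.
\end{align*}
\end{prop}

\begin{proof}
We start with $Z_-$, and take $\rho$ from Proposition \ref{prop:upper}.

\emph{Step 1: fixing the position of the kink.} Let
\[
\Phi(\varphi)=-\langle\dot u,\varphi\rangle\,\exp\Bigl(-\frac{\langle u,\varphi\rangle^2}{2\hbar}\Bigr)\,\one_{\{\|\varphi-k_T\|_{-1}\le\rho^2\eps\}}\,.
\]
We have $\langle u,k_T\rangle=0$ and $-\langle\dot u,k_T\rangle=\|\dot k_T\|$, and the derivatives of $u$ are bounded in $H^1_-$. Hence $0\le\Phi\le C$. We claim that, uniformly for $\varphi\in\cN_-$,
\begin{equation}\label{eq:FP}
\int_{-T}^T\Phi(\varphi^\tau)\,d\tau=\sqrt{2\pi\hbar}\,\bigl(1+O(\hbar^\infty)\bigr)\,.
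\end{equation}
The left side is translation invariant, so we may assume $\|\varphi-k_T\|_{-1}\le\rho\eps$. For $|\tau|\le T$, the function $v=k_T^\tau-k_T$ satisfies $c\min(|\tau|,1)\le\|v\|\le C|\tau|$ and $\|\dot v\|\le C\min(|\tau|,1)$. Since $\|v\|^2\le\|v\|_{-1}\|v\|_1$, the norms $\|v\|_{-1}$ and $\|v\|$ are comparable. So the indicator in $\Phi(\varphi^\tau)$ equals $1$ for $|\tau|\le c\rho^2\eps$, and $0$ for $C\rho^2\eps\le|\tau|\le T$. For $|\tau|\le C\rho^2\eps$, the function $x(\tau)=\langle u,\varphi^\tau\rangle$ has derivative $-\langle\dot u,\varphi^\tau\rangle\ge\sqrt S/2$, and $|x(0)|\le C\rho\eps$. After the change of variables $\tau\mapsto x$, the left side of \eqref{eq:FP} lies between the integrals of $e^{-x^2/2\hbar}$ over $\{|x|\le c\rho^2\eps\}$ and over $\R$. This proves the claim.

We integrate \eqref{eq:FP} over the translation invariant set $\cN_-$. By Proposition \ref{prop:upper}(ii),
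\begin{equation}\label{eq:ZFP}
Z_-(T)=\frac{2T}{\sqrt{2\pi\hbar}}\,\nu_-(\Phi)\bigl(1+O(\hbar^\infty)\bigr)+e^{-S/\hbar}O(\hbar^\infty)\,.
\end{equation}

\emph{Step 2: the Gaussian integral.} We apply \eqref{eq:shift} with $f=k_T$. By \eqref{eq:kT}, the linear term is $O(\hbar^\infty)$ on the support of $\Phi$. Thus
\begin{equation}\label{eq:local}
\nu_-(\Phi)=\sqrt S\,e^{-S/\hbar}\bigl(1+O(\hbar^\infty)\bigr)\,\E\Bigl[(1-\eps Y)\,e^{-\mathcal Q-\sum_{j\ge3}\eps^{j-2}R_{f,j}}\,\one_{\{\|\phi\|_{-1}\le\rho^2\}}\Bigr]\,,
\end{equation}
where $Y=\langle\dot u,\phi\rangle/\|\dot k_T\|$ and $\mathcal Q=\frac12\langle u,\phi\rangle^2+\frac12\int_\Lambda w_T\wick{\phi^2}$. For $r'\in\{1,r\}$, with $r$ as in Lemma \ref{lem:det}, Gaussian integration gives
\[
\E\,e^{-r'\mathcal Q}=\dt(1+r'\cK_T)^{-1/2}\exp\Bigl(-\frac{r'}2\langle u,Gu\rangle+\frac{r'z_T}2\int_\Lambda w_T\Bigr)\,.
\]
Therefore
\begin{equation}\label{eq:gauss}
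\E\,e^{-r\mathcal Q}\le C\,,\qquad\E\,e^{-\mathcal Q}=\fD^{-1/2}\exp\Bigl(\frac{z\ell}2\int_\R w\Bigr)+O(\hbar^\infty)\,.
\end{equation}

\emph{Step 3: higher orders.} Let $\mathcal G$ be the event where $\|\phi\|_{-1}\le\rho^2$ and $|R_{f,j}|\le\rho_1$ for all $j\ge3$. By Lemma \ref{lem:nelson}, \eqref{eq:tails} and the Cauchy--Schwarz inequality, $\mathcal G^c$ contributes at most
\[
\exp\bigl(T^C+C\rho^4-c(\rho_1/T^C)^{1/p}\bigr)
\]
to the expectation in \eqref{eq:local}. We take for $\rho_1$ a power of $T$ so large that this bound and $\PP(\mathcal G^c)$ are $O(\hbar^\infty)$. On $\mathcal G$, Taylor's formula gives
\[
(1-\eps Y)\,e^{-\sum_{j\ge3}\eps^{j-2}R_{f,j}}=1+\sum_{i=1}^{2N-1}\eps^iP_i+O(\hbar^NT^{C_N})\,.
\]
Here $P_i$ is a polynomial in $Y$ and the $R_{f,j}$. It does not depend on $\hbar$, it has parity $(-1)^i$ in $\phi$, and each of its moments is bounded by a power of $T$. By H\"older's inequality and \eqref{eq:gauss}, we can remove the restriction to $\mathcal G$ in $\E[P_ie^{-\mathcal Q}\one_{\mathcal G}]$ at the cost of $O(\hbar^\infty)$. The odd terms then vanish. We set $b_j^-(T)=\E[P_{2j}e^{-\mathcal Q}]/\E e^{-\mathcal Q}$. Together with \eqref{eq:ZFP}--\eqref{eq:gauss}, this gives the expansion of $Z_-$.

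For $Z_+$, the set $\cN_+$ is the disjoint union of two balls of equal measure. We apply \eqref{eq:shift} with $f=1$, for which $\cS(f)=0$, $\cS'(f)=0$ and $V''(f)=0$. We then repeat Step 3 with $Y=\mathcal Q=0$ and with $\rho$ in place of $\rho^2$.
\end{proof}

\section{Estimate on the spectral gap}\label{sec:gap}

Let $T_1$ be any integer in $[L^2,4L^2]$. All the estimates below are uniform in this choice. We denote by $\lambda_0^\pm\ge\lambda_1^\pm\ge\cdots$ the eigenvalues of $\cT\coloneqq e^{-2T_1H}$ on the even and on the odd functions. Thus
\begin{equation}\label{eq:traces}
Z_\pm(2nT_1)=\sum_{i\ge0}\bigl((\lambda_i^+)^n\pm(\lambda_i^-)^n\bigr)\,.
\end{equation}

\subsection{Separation from the excited levels}

\begin{lemma}[Second gap]\label{lem:second}
As $\hbar\to0$, we have $\lambda_0^\pm\to1$ and $\sum_{i\ge1}\lambda_i^\pm\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:traces} and Proposition \ref{prop:Z}, $\sum_i\lambda_i^\pm$ and $\sum_i(\lambda_i^\pm)^2$ both tend to $1$. The eigenvalue $\lambda_0^\pm$ is at least the ratio of the second sum to the first, and at most the first sum.
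\end{proof}

\subsection{Paths which stay in one well}
Let $\chi_\pm$ be the multiplication by the indicator of $\{\pm\int_\T\phi>0\}$ on $L^2(\mu)$, so that $\chi_++\chi_-=1$. We define
\[
a_\pm=\bigl(\chi_\pm e^{-H/T_1}\chi_\pm\bigr)^{T_1^2}\,,\qquad a=a_++a_-\,,\qquad D=\cT-a^2\,.
\]
These operators are self-adjoint, and $a$ and $D$ commute with $\sigma$. Let us insert $\chi_++\chi_-$ in $\cT$ at each point of the time grid $T_1^{-1}\Z\cap[0,2T_1]$. Then $a^2$ collects the two terms of constant sign, and $D$ collects the others. In particular, $a^2$ and $D$ are positivity preserving, with sum $\cT$. Hence $\|a\|^2\le\|\cT\|\le2$.

\begin{lemma}[Crossing operators]\label{lem:ops}
We have $\|D\|\le e^{-2c_0/\hbar}$ for some $c_0>0$. For each fixed $j\ge0$, we have $\|a_+D^ja_-\|\le\exp(-S/\hbar+T_1^{C})$ when $\hbar$ is small enough.
\end{lemma}

\begin{proof}
By \eqref{eq:FK} with $T=4T_1$, $\Tr D^2$ is at most the $\nu_+$-measure of the event that $q$ has opposite signs at two consecutive grid points. This event is a union of $O(T_1^2)$ events, each defined by two sign conditions. The first bound follows from Lemma \ref{lem:cross}(i) and Proposition \ref{prop:upper}(i).

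We have $a_+a_-=0$. For $j\ge1$, positivity gives
\[
\|a_+D^ja_-\|^2\le\|a_+\cT^ja_-\|^2\le\Tr\bigl(a_+^2\cT^ja_-^2\cT^j\bigr)\le\nu_+(\cC)\,,
\]
with $T=4(j+1)T_1$. Here $\cC$ is the event that $q\ge0$ at the grid points of an interval of length $2T_1$, and $q\le0$ at those of a disjoint interval of the same length. Let $f\in\cC\cap H^1_+$ with $\cS(f)\le2S$. Between consecutive grid points, $q$ varies by at most $(4S/\ell T_1)^{1/2}\le\frac12$. So Lemma \ref{lem:cross}(ii) applies and gives $\cS(f)\ge2S-\hbar$. We conclude again by Proposition \ref{prop:upper}(i).
\end{proof}

\subsection{Substitution at all levels}
We set $\lambda_*=e^{-c_0/\hbar}$ and $\tilde\lambda_i^\pm=\max(\lambda_i^\pm,\lambda_*)$.

\begin{prop}[Pairing of even and odd levels]\label{prop:pairs}
There are integers $J$ and $C_1$ such that, for $\hbar$ small enough and for all $i\ge0$,
\[
|\tilde\lambda_i^+-\tilde\lambda_i^-|\le C\max(\tilde\lambda_i^+,\tilde\lambda_i^-)^{-J}\exp\bigl(-S/\hbar+T_1^{C_1}\bigr)\,.
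\]
\end{prop}

\begin{proof}
For $\lambda\in[\lambda_*,2]$, consider the compact nonnegative operator
\[
K(\lambda)=a(\lambda-D)^{-1}a\,.
\]
Let $\kappa_0^\pm(\lambda)\ge\kappa_1^\pm(\lambda)\ge\cdots$ be its eigenvalues on the even and on the odd functions. We have $\cT-\lambda=a^2-(\lambda-D)$ with $\lambda-D>0$. By the Birman--Schwinger principle,
\begin{equation}\label{eq:BS}
\lambda_i^\pm>\lambda\iff\kappa_i^\pm(\lambda)>1\,.
\end{equation}
The multiplication by $g=\chi_+-\chi_-$ maps the even functions unitarily onto the odd ones. The counterpart of \eqref{eq:gs} is the identity
\[
\langle g\psi,K(\lambda)g\psi\rangle=\langle\psi,K(\lambda)\psi\rangle-4\operatorname{Re}\bigl\langle\psi,a_+(\lambda-D)^{-1}a_-\psi\bigr\rangle\,.
\]
Its last term involves only paths which join the two wells. We fix an integer $J\ge S/c_0$ and write
\[
(\lambda-D)^{-1}=\sum_{j<J}\lambda^{-j-1}D^j+(D/\lambda)^J(\lambda-D)^{-1}\,.
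\]
The remainder has norm at most $2\lambda^{-1}e^{-S/\hbar}$. By Lemma \ref{lem:ops} and the min-max principle, we get
\begin{equation}\label{eq:kappa}
|\kappa_i^+(\lambda)-\kappa_i^-(\lambda)|\le\delta(\lambda)\coloneqq C\lambda^{-J}\exp\bigl(-S/\hbar+T_1^{C_1}\bigr)\,.
\end{equation}
Next, for $\lambda_*\le\lambda'<\lambda\le2$, the functional calculus of $D$ gives
\[
K(\lambda')\ge\Bigl(1+\frac{\lambda-\lambda'}3\Bigr)K(\lambda)\,.
\]
Assume that $\lambda\coloneqq\tilde\lambda_i^+>\lambda'\coloneqq\tilde\lambda_i^-$, the other case being symmetric. By \eqref{eq:BS} and continuity, $\kappa_i^+(\lambda)\ge1$ and $\kappa_i^-(\lambda')\le1$. With \eqref{eq:kappa}, this yields
\[
1\ge\Bigl(1+\frac{\lambda-\lambda'}3\Bigr)\bigl(1-\delta(\lambda)\bigr)\,.
\]
Hence $\lambda-\lambda'\le6\delta(\lambda)$ if $\delta(\lambda)\le\frac12$. If $\delta(\lambda)>\frac12$, the same bound is trivial.
\end{proof}

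\subsection{Proof of Theorem \ref{th:main}}
We choose $n=T_1^{C_1+1}$ and $T=2nT_1$, which is admissible for a suitable $A$. Let $\lambda_i=\max(\lambda_i^+,\lambda_i^-)$. By Proposition \ref{prop:pairs},
\begin{align*}
\bigl|(\lambda_i^+)^n-(\lambda_i^-)^n\bigr|&\le\bigl|(\tilde\lambda_i^+)^n-(\tilde\lambda_i^-)^n\bigr|+\lambda_*^{n-1}\lambda_i\\
&\le Cn\,\lambda_i^{\,n-1-J}\exp\bigl(-S/\hbar+T_1^{C_1}\bigr)+\lambda_*^{n-1}\lambda_i\,.
\end{align*}
By Lemma \ref{lem:second}, $\sum_{i\ge1}\lambda_i\le\frac12$. So the sum of the right side over $i\ge1$ is at most
\[
Cn2^{-n}\exp\bigl(-S/\hbar+T_1^{C_1}\bigr)+\lambda_*^{n-1}=e^{-S/\hbar}O(\hbar^\infty)\,.
\]
Let $E^+$ and $E^-$ be the lowest even and odd eigenvalues of $H$. Then \eqref{eq:traces} becomes
\[
Z_\pm(T)=e^{-TE^+}\pm e^{-TE^-}+e^{-S_\pm/\hbar}O(\hbar^\infty)\,.
\]
By Proposition \ref{prop:Z}, it follows that
\[
\tanh\frac{T(E^--E^+)}2=\frac{Z_-(T)}{Z_+(T)}\bigl(1+O(\hbar^\infty)\bigr)\,,
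\]
and that the right side is positive and exponentially small. With Lemma \ref{lem:second}, this shows that $E_0=E^+$ and $E_1=E^-$, and that both are simple. Dividing the two expansions of Proposition \ref{prop:Z}, we obtain
\begin{equation}\label{eq:almost}
\frac{E_1-E_0}{\Gamma_\hbar}=1+\sum_{j=1}^{N-1}c_j(T_1)\hbar^j+O\bigl(\hbar^NT_1^{C_N}\bigr)\,,
\end{equation}
with coefficients $c_j(T_1)$ independent of $\hbar$ and $N$.

It remains to remove the dependence on $T_1$. Let $T_1$ be a large integer and $\hbar_1=e^{-\sqrt{T_1}}$. For all $\hbar\in[\hbar_1,2\hbar_1]$, both $T_1$ and $T_1+1$ belong to $[L^2,4L^2]$. The left side of \eqref{eq:almost} is the same for these two values. Hence the polynomial
\[
\sum_{j=1}^{N-1}\bigl(c_j(T_1+1)-c_j(T_1)\bigr)\hbar^j
\]
is $O(\hbar_1^NT_1^{C_N})$ on $[\hbar_1,2\hbar_1]$, and its $j$-th coefficient is $O(\hbar_1^{N-j}T_1^{C_N})$. As $N$ is arbitrary, $c_j(T_1)$ converges to a limit $c_j$ faster than any power of $e^{-\sqrt{T_1}}$. For $T_1=\lceil L^2\rceil$, we thus have $c_j(T_1)=c_j+O(\hbar^\infty)$. Using \eqref{eq:almost} with $N+1$ in place of $N$ gives \eqref{eq:main}.\qed

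\appendix

\section{Proof of Lemma \ref{lem:nelson}}\label{app:nelson}

We follow Nelson's argument \cite{Ne,Si74} and keep track of $\hbar$, $T$ and $f$. Let $G_K$ be the covariance of $\phi_K$, with $K\ge2$. For $2\le j\le2p$, the Hausdorff--Young inequality gives, uniformly in $T\ge1$,
\[
\|G\|_{L^j(\Lambda)}+\|G_K\|_{L^j(\Lambda)}\le C\,,\qquad\|G-G_K\|_{L^j(\Lambda)}\le CK^{-2/j}\,,
\]
where the kernels are seen as functions of the difference of their arguments. By Wick's theorem and Schur's test, we deduce that for $1\le j\le2p$
\[
\Bigl\|\int_\Lambda h\,\wick{\phi^j}\Bigr\|_{L^2(\PP)}\le C\sqrt T\,\|h\|\,,\qquad\Bigl\|\int_\Lambda h\bigl(\wick{\phi^j}-\wick{\phi_K^j}\bigr)\Bigr\|_{L^2(\PP)}\le CK^{-1/2p}\|h\|\,.
\]
The bounded shift $z_T$ of the Wick constant only adds terms of lower degree. The Sobolev inequality gives $\|V^{(j)}(f)\|\le CB^{2p}$, whence the bound on $R_{f,j}$.

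Let $X=R_f+\kappa\int_\Lambda\wick{\phi^2}$, and let $X_K$ be the same expression with $\phi_K$ in place of $\phi$. Then $\|X-X_K\|_{L^2(\PP)}\le CB^{2p}K^{-1/2p}$. With $\psi=\eps\phi_K$ and $v=v_K+z=O(\log K)$, the integrand of $X_K$ is
\[
\frac1\hbar\Bigl(V(f+\psi)-V(f)-V'(f)\psi+\kappa\psi^2\Bigr)+\frac1\hbar\bigl((e^{-\hbar v\partial^2/2}-1)V\bigr)(f+\psi)-\kappa v\,.
\]
By Taylor's formula and the choice of $\kappa$, the first bracket is at least
\[
a_0\psi^2\int_0^1(1-t)(f+t\psi)^{2p-2}\,dt\ge c\psi^{2p}\,.
\]
The other two terms are bounded in absolute value by $C(\log K)^p(1+|f|^{2p-2}+|\psi|^{2p-2})$. Since $\hbar\le1$, Young's inequality gives $X_K\ge-CB^{2p}(\log K)^{p^2}$. By \eqref{eq:tails},
\[
\PP\bigl(X<-CB^{2p}(\log K)^{p^2}\bigr)\le C\exp\bigl(-cK^{1/2p^2}\bigr)\qquad\text{for all }K\ge2\,.
\]
In particular $\PP(X<-CB^{2p}y)\le Ce^{-y^2}$ for $y\ge0$. Therefore $\E e^{-4X}\le\exp(CB^{4p})$.

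Next, with $\Pi^\perp=1-\Pi$, we have
\[
\int_\Lambda\wick{\phi^2}\le\|\Pi\phi\|^2+\int_\Lambda\wick{(\Pi^\perp\phi)^2}+CT\,,
\]
where the Wick square on the right is taken with respect to the covariance $G\Pi^\perp$. Since $8\kappa\|G\Pi^\perp\|\le\frac12$,
\[
\E\exp\Bigl(4\kappa\int_\Lambda\wick{(\Pi^\perp\phi)^2}\Bigr)=\dt(1-8\kappa G\Pi^\perp)^{-1/2}\le e^{C\Tr G^2}\le e^{CT}\,.
\]
The bound on $e^{-2R_f}=e^{-2X}e^{2\kappa\int\wick{\phi^2}}$ now follows from the Cauchy--Schwarz inequality.

For the last bound, we repeat the argument with $X=\mathcal V+CT/\hbar$ and $f=0$, using $V(\psi)\ge c\psi^{2p}-C$ in place of Taylor's formula.\qed

\section{The quartic potential}\label{app:quartic}

We prove Corollary \ref{cor:quartic}. Here $k(t)=\tanh(mt/2)$ and $w(t)=-\frac32m^2\cosh^{-2}(mt/2)$, which gives the values of $M$ and $\int_\R w$. The potential $w$ is reflectionless, with eigenvalues $-m^2$ and $-m^2/4$. The one-dimensional Fredholm determinant is the Jost function \cite[Chapter 5]{Si05}, so for $\omega>0$
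\[
\det\bigl(1+w(\omega^2-\partial_t^2)^{-1}\bigr)=\frac{(\omega-m)(2\omega-m)}{(\omega+m)(2\omega+m)}\,,\qquad\Tr\bigl(w(\omega^2-\partial_t^2)^{-1}\bigr)=-\frac{3m}\omega\,.
\]
The determinant in \eqref{eq:D} is the product of the corresponding regularized determinants over the Fourier modes in $x$, with $\omega^2=\omega_j^2+s$. The mode $j=0$ contributes $e^3s/(12m^2)+o(s)$. This proves \eqref{eq:Dquartic}.

With $\omega=(m^2+\xi^2)^{1/2}$, let
\[
\Theta(\xi)=\log\frac{(\omega-m)(2\omega-m)}{(\omega+m)(2\omega+m)}+\frac{3m}\omega\,,\qquad\Theta_0(\xi)=\Theta(\xi)-\log\frac{\xi^2}{\omega^2}\,.
\]
The function $\Theta_0$ is smooth, it is $O(\xi^{-2})$ together with its derivatives, and $e^{\Theta_0(0)}=e^3/12$. By the product formula for $\sinh$ and Poisson summation, as $\ell\to\infty$,
\[
\fD=\Bigl(\frac{\ell/2}{\sinh(m\ell/2)}\Bigr)^2\exp\sum_{j\in\Z}\Theta_0\Bigl(\frac{2\pi j}\ell\Bigr)=\ell^2\exp\Bigl(\frac\ell{2\pi}\int_\R\Theta+o(1)\Bigr)\,.
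\]
We have used that $\int_\R\log(\xi^2/\omega^2)\,d\xi=-2\pi m$. Differentiating in $\theta\in[0,\pi/2]$, one checks the identity (compare \cite{CCG})
\[
\int_\R\Bigl(\log\frac{\omega-m\sin\theta}{\omega+m\sin\theta}+\frac{2m\sin\theta}\omega\Bigr)d\xi=-4m(\sin\theta-\theta\cos\theta)\,.
\]
Adding the cases $\theta=\pi/2$ and $\theta=\pi/6$ gives $\int_\R\Theta=4\pi M_1$. Hence $\fD=\ell^2e^{2\ell M_1}(1+o(1))$. Since $\ell z_\ell\to0$, the double limit follows from Theorem \ref{th:main}.\qed

\end{document}
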